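# Permutation cycles and off-diagonal long-range order in the weakly interacting Bose gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare the random permutation in the path integral of $N$ interacting bosons with that of the ideal gas, in three dimensions, at fixed density and below the ideal condensation temperature. For a smooth repulsive pair potential $gv$ of finite range, we prove that the total variation distance between the two permutation laws tends to zero if $g\le N^{-1/2}(\log N)^{-20}$. It tends to one if $g$ is small but $N^{1/2}g\to\infty$. Up to logarithms, this identifies the largest coupling at which all cycle statistics are those of the ideal gas. That coupling lies far beyond the Gross–Pitaevskii scale $N^{-2/3}$. Below it, the sum of the long-cycle probabilities equals the off-diagonal long-range order parameter. The main tool is a screening estimate for density fluctuations at fixed permutation.

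## I. Introduction

The canonical partition function of $N$ bosons in a periodic box of volume $V=L^3$ is a sum over permutations,

$$
Z_N=\sum_P Z_P,\qquad Z_P=\frac1{N!}\int dx\,\langle x|e^{-\beta\mathcal H}|Px\rangle,\qquad
\mathcal H=-\frac12\sum_i\Delta_i+g\sum_{i<j}v(x_i-x_j). \tag{1}
$$

We take $g\ge0$ and a fixed smooth, even, compactly supported $v\ge0$ with $v(0)>0$. After rescaling lengths we may set $\beta=1$. Throughout, $L\to\infty$ and $N/V\to\eta>\eta_c=\zeta(3/2)/(2\pi)^{3/2}$. The permutation $P$ has probability $\pi^g_P=Z_P/Z_N$. We write $\pi_k$ for the probability that a given particle lies on a cycle of length $k$, and $\rho_N(x,y)$ for the one-particle density matrix, normalized to trace $Z_N$.

For the ideal gas, Chevallier and Krauth [1] showed that $\sum_{k\ge L^2}\pi_k$ equals the off-diagonal long-range order parameter (see also [2,3]). They also related the longest cycle to that of a uniform permutation. The ideal gas is now understood in detail [4–7], and long cycles have been identified with the condensate in mean-field models [8,9].

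Much less is known for short-range interactions. Condensation has been proved in the Gross–Pitaevskii regime [10] and, in a recent preprint, for dilute hard spheres at low temperature in the thermodynamic limit [11]. These are statements about $\rho_N$. For the cycles, there are a first-order calculation of effective weights [12], an argument that infinite cycles and long-range order occur together for potentials of positive type [13], and a variational formula for the free energy [14]. To our knowledge, the law of the permutation has not been determined for a short-range interaction in the condensed phase.

In this paper we study the distance $d_N=\frac12\sum_P|\pi^g_P-\pi^0_P|$, where $g$ may depend on $N$. We prove that

$$
d_N\to0\qquad\text{if}\quad g\le N^{-1/2}(\log N)^{-20}. \tag{2}
$$

Conversely, there is a constant $g_0=g_0(v,\eta)>0$ such that

$$
d_N\to1\qquad\text{if}\quad g\le g_0\ \text{ and }\ N^{1/2}g\to\infty. \tag{3}
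$$

Under the hypothesis of (2), we also prove that

$$
\frac1V\int dy\,\Big|\frac{V\rho_N(0,y)}{Z_N}-\sum_{k\ge L^2}\pi_k\Big|\to0,\qquad \sum_{k\ge L^2}\pi_k\to1-\frac{\eta_c}{\eta}. \tag{4}
$$

Equation (4) extends the identity of [1], in spatial mean, to the interacting gas. Equation (2) concerns the joint law of all cycle counts, from the fixed points to the longest cycle. The scattering length is asymptotic to $g\int v/4\pi$, so the Gross–Pitaevskii regime corresponds to $g\propto N^{-2/3}$.

Sections II and III introduce the loop representation and estimates for a single trajectory, which are derived in the appendices. Section IV proves that density fluctuations are screened. This allows us to add, merge and open cycles (Section V), and to deduce (2) in Section VI and (4) in Section VII. Section VIII proves (3).

## II. Loop representation of the permutation probabilities

The constants $c,C>0$, and those implied by $\lesssim$, depend only on $v$ and $\eta$. The periodic heat kernel $G_t$ satisfies

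- $G_t\le G_t(0)\asymp t^{-3/2}+V^{-1}$, and $G_t\le(t'/t)^{3/2}G_{t'}$ for $t\le t'$;
- $VG_t=1+O(e^{-ct/L^2})$ for $t\ge L^2$;
- $G_t(x)\lesssim G_{2t}(x')$ for $t\ge1$ and $|x-x'|\lesssim1$.

Moreover $v\lesssim G_1$. We put $v_0=\int v$ and $z_k=VG_k(0)$.

By the Feynman–Kac formula, a cycle of length $k$ is a Brownian loop made of $k$ *legs* $\omega_j(t)$, $0\le t\le1$. For two sets of legs, define

$$
\langle A,B\rangle=g\int_0^1dt\sum_{i\in A,\,j\in B}\Big[v(\omega_i(t)-\omega_j(t))-\frac{v_0}V\Big]. \tag{5}
$$

For $r\ge1$, let $\langle A,B\rangle_r$ be the same form with $v$ replaced by $v_0G_{r^2}$. This smoothed form is positive semidefinite. Up to a function of $|A|$, the potential energy of $A$ is

$$
H(A)=\tfrac12\langle A,A\rangle-g|A|\Big[\frac{v(0)-v_0/V}{2}+\sum_{j\ge1}m_j\Big],\qquad m_j=(v*G_j)(0)-\frac{v_0}V. \tag{6}
$$

Here $|m_j|\lesssim j^{-3/2}e^{-cj/L^2}$. For disjoint sets, $H(A\cup B)=H(A)+H(B)+\langle A,B\rangle$.

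A *type* $n=(n_k)$ specifies the number of loops of each length. Let $\mathbb Q_n$ be the law of independent Brownian loops of this type with uniform roots. Put $\Xi(n)=\mathbb Q_n[e^{-H}]$ and $\mathbb P_n=e^{-H}\mathbb Q_n/\Xi(n)$. If $P$ has type $n$, then

$$
\pi^g_P=\pi^0_P\,\frac{\Xi(n)}{\mathbb Q[\Xi]},\qquad \mathbb Q(n)\propto\prod_k\frac{(z_k/k)^{n_k}}{n_k!}, \tag{7}
$$

where $\mathbb Q$ is the ideal-gas law on types with $N$ legs. The mean of $H$ for one loop is $g\alpha_k$, where

$$
\alpha_k=\frac k2\sum_{j=1}^{k-1}\Big[\frac{\int vG_jG_{k-j}}{G_k(0)}-\frac{v_0}V\Big]-k\sum_{j\ge1}m_j . \tag{8}
$$

These are first-order cycle weights of the kind computed in [12].

We describe $\mathbb Q$ by separating the zero mode, as in [2,4,7]. Writing $z_k/k=q_k+1/k$ splits $n_k$ into $n_k'+n_k''$. The weights $\prod_k k^{-n_k''}/n_k''!$ sum to one at any fixed particle number. Hence the $n_k'$ are independent Poisson variables of means $q_k$, conditioned on $\sum kn_k'\le N$, and $n''$ is the type of a uniform permutation of the remaining particles. We have

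$$
q_k\lesssim Vk^{-5/2}e^{-ck/L^2},\qquad \sum kq_k=(\eta_c+o(1))V,\qquad\sum k^2q_k\lesssim L^4, \tag{9}
$$

so the conditioning event has probability tending to one. The joint factorial moments of $n''$ are bounded by those of independent Poisson variables of means $1/k$. For $a_k\ge0$, this gives

$$
\mathbb Q\big[e^{\sum a_kn_k''}\,\big|\,n'\big]\le\exp\sum_{k\le N}\frac{e^{a_k}-1}{k}. \tag{10}
$$

We use the scales

$$
\Lambda=\log L,\quad R=V^{1/4},\quad M=V^{3/4},\quad K=\lceil M/\Lambda^6\rceil,\quad\gamma=\Lambda^{-14}, \tag{11}
$$

and call a quantity *negligible* if it is $O(e^{-c\Lambda^2})$. For $k\ge K$, the function $VG_k-1$ is negligible, and so is $\alpha_k$ by (8). In Sections III–V and the appendices we assume $g\le\gamma/R^2$. Thus $gM\le\gamma R$ and $gM^2/V\le\gamma$.

From now on a type may have up to $2N$ legs and may contain one open path. This path is either a Brownian motion of fewer than $3K$ legs started at a uniform point, or a bridge of at least $3K$ legs with prescribed ends. For every type and every $g$,

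$$\mathbb Q_n[H]\lesssim gV.$$

Indeed, cross terms have mean zero by translation invariance. Within a trajectory of $k$ legs, the displacement over $j$ legs has density $\lesssim\min(j,k-j)^{-3/2}+V^{-1}$, so that trajectory has mean energy $\lesssim gk$.

## III. One trajectory in the field of the others

A *free strand* is a loop with uniform root, or a Brownian motion with uniform starting point. A *bridge* will always have prescribed ends and at least $K$ legs. A *strand* is either of these. A *block* is a bridge, or a family of independent free strands, with at most $2M$ legs in all. We write $\mathbb E$ and $\Pr$ for its law without interaction.

The legs of $A$ generate a field of period 1 in time,

$$W_A(t,x)=g\sum_{j\in A}\big[v(x-\omega_j(t))-v_0/V\big].$$

Let $W_A^r$ be the field, of zero spatial mean, generated in the same way by $v-v_0G_{r^2}$. The integrals of $W_A$ and $W^r_A$ along a block $S$ are $\langle S,A\rangle$ and $\langle S,A\rangle-\langle S,A\rangle_r$.

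For a periodic field $W$ with Fourier coefficients $W_p(t)$, $p\ne0$, put $w_p=\int_0^1W_p\,dt$ and $b_p^2=\int_0^1|W_p|^2dt$. With $s$ running over $1,2,4,\dots$, define

$$
\begin{gathered}
b^2=V\sum_p(1+p^2)^3b_p^2,\qquad D^2=\sum_p\frac{|w_p|^2}{p^2},\qquad \kappa_s^2=sV\!\!\sum_{1/(2s)<|p|\le1/s}\!\!|w_p|^2,\\
\kappa=b+\sum_s\kappa_s,\qquad \|W\|=\kappa+\sqrt M\,D .
\end{gathered}\tag{12}
$$

Then $\sum s\kappa_s^2\lesssim VD^2\lesssim b^2+\sum s\kappa_s^2$.

Let $\mathcal V(A)=g\int_0^1\sum_{i,j\in A}v(\omega_i-\omega_j)\,dt$, which increases with $A$. We have

$$
b(W_A)^2+b(W^r_A)^2+g\langle A,A\rangle_r\lesssim g\mathcal V(A),\qquad
\kappa_s(W_A)^2\lesssim sg\langle A,A\rangle_{r'}\quad(1\le r'\le s). \tag{13}
$$

For the first bound, divide the box into cubes of a small fixed size. Since $v(0)>0$, $\mathcal V(A)$ dominates $cg\int_0^1\sum(\text{cube occupation})^2dt$, and Young's inequality does the rest. The second bound follows from Parseval's identity. It holds for $W_A^r$ with the extra factor $\min(1,r/s)^4$, because $|\hat v(p)-v_0e^{-r^2p^2/2}|\lesssim\min(1,r^2p^2)$.

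Let $f(x)=e^{-x}-1+x$, which is convex and nonnegative. Let $X$ be the integral of $W$ along a strand of $k\le2M$ legs, and put $\sigma^2=kD^2+\kappa^2$. In Appendix A we show that, for $|\lambda|\sigma\le c$,

$$
|\mathbb EX|\lesssim\kappa,\qquad\mathbb Ef(\lambda X)\lesssim\lambda^2\sigma^2. \tag{14}
$$

For a free strand, moreover,

$$
\mathbb EX=0,\qquad\mathbb Ef(\lambda X)\lesssim\lambda^2\min\big\{k(D^2+b^2/V),\ k^{3/2}\kappa^2/V\big\}. \tag{15}
$$

For a bridge, with no smallness assumption on $W$,

$$
\Pr\big(X\le C\kappa-c\sqrt k\,D\big)\ge c. \tag{16}
$$

Appendix B treats self-interactions. For a strand of $k\le 2M$ legs and each fixed $\lambda>0$,

$$
\mathbb EH^2+\mathbb Ef(\lambda H)\lesssim\tau_k:=\Lambda^4\gamma^2\big(k/V+k^4/V^3\big). \tag{17}
$$

For two independent bridges of at most $2M$ legs, $\mathbb E\langle S,S'\rangle^2\lesssim\tau_{2M}\lesssim\Lambda^4\gamma^2$.

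For a block $S$, put $\mu_S(s,t)=\sup_x\sum_{j\in S}G_{s^2}(x-\omega_j(t))$. Let $O_S$ be the event that $\mu_S(s,t)\le C_1\gamma R/s$ for all $t$ and all dyadic $s\le R$. For any large constant $C_1$, Appendix B also gives

$$
\Pr(O_S^c)\lesssim e^{-cC_1\gamma R},\qquad\mathbb E\big[e^{3\langle S,S\rangle_r};O_S\big]\lesssim e^{C\gamma R/r}\quad(r\ge1), \tag{18}
$$

with $c$ independent of $C_1$.

The cross terms inside a block sum to at least $-CgM^2/V\ge-C\gamma$. Multiplying (14), (15) and (17) over the strands of a block therefore gives, for a small constant $c_1$,

$$
\mathbb Ee^{-3(H(S)-\mathbb EH(S))}\lesssim1,\qquad \mathbb Ee^{-3X}\lesssim1\quad\text{if }\|W\|\le c_1, \tag{19}
$$

where $X$ is now the integral of $W$ along the whole block.

## IV. Screening of density fluctuations

Call a type *admissible* if at least $c_0V$ legs belong to trajectories of length at least $M$, where $c_0=(\eta-\eta_c)/2$. Let $\Omega$ be the set of all legs. Remove at most two given blocks from $\Omega$, an arc being regarded as a bridge between its ends, and let $A$ be the remainder. We show that, uniformly over admissible types and outside an event of negligible $\mathbb P_n$-probability,

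$$
b(W_A)\lesssim\gamma,\qquad\kappa(W_A)\lesssim\Lambda^{-2},\qquad MD(W_A)^2\lesssim\Lambda^4. \tag{20}
$$

The mechanism is that a large field would push every long bridge towards negative energy. This is impossible for all of them at once, because the smoothed energy is nonnegative.

*Crude bounds.* Jensen's inequality gives $\mathbb P_n(H>\mathbb Q_n[H]+t)\le e^{-t}$. Outside a negligible event we thus have $\mathcal V(\Omega)\lesssim\gamma R^2$. By (13), every $B\subset\Omega$ then satisfies

$$
b(W_B)+b(W_B^r)\lesssim\gamma,\qquad\kappa(W_B)\lesssim\gamma\sqrt L. \tag{21}
$$

Let $S$ be a block and $A=\Omega\setminus S$. Given $A$, the law of $S$ has density $e^{-h}/Z_S$, where $h=\langle S,A\rangle+H(S)$. Since $v\ge0$, we have $h\ge-CgM$. If $\mathcal V(A)\lesssim\gamma R^2$, then (14) gives $\mathbb Eh\lesssim gM+\gamma\sqrt L\lesssim\gamma R$. The density is then at most $e^{C\gamma R}$. We fix $C_1$ so large that, by (18), $O_S$ fails with negligible $\mathbb P_n$-probability.

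By (13), $\kappa_s(W_S)^2\lesssim sg^2M\sup_t\mu_S(s,t)$. On $O_S$ this is $O(\gamma^3)$ for $s\le R$. For $s>R$ it is $O(\gamma^2R^2/s^2)$, because $\mu_S\lesssim M/s^3$. Together with (21), this shows that the field of a block is small:

$$
\|W_S\|+\|W_S^r\|\lesssim\gamma. \tag{22}
$$

It therefore suffices to prove (20) for $A=\Omega$.

*One block.* Let $X^r$ be the integral of $W^r_A$ along $S$. Then

$$h=\langle S,\Omega\rangle_r-\langle S,S\rangle_r+X^r+H(S).$$

If $\|W_A^r\|\le c_1$, Hölder's inequality with (18) and (19) yields

$$
\mathbb P_n\big(\langle S,\Omega\rangle_r>T,\ O_S\,\big|\,A\big)\lesssim e^{-T+C\gamma R/r-\mathbb EH(S)}/Z_S .
$$

For a family of free strands, $Z_S\ge e^{-\mathbb EH(S)}$ by Jensen's inequality. For a bridge, (17) gives $\mathbb EH(S)=o(1)$ and $\Pr(H(S)>1)=o(1)$. Hence (16) gives

$$Z_S\ge c\exp\big[c\sqrt{|S|}\,D(W_A)-C\kappa(W_A)\big].$$

Outside a negligible event, $\|W^r_A\|\le c_1$ thus implies

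$$
\langle S,\Omega\rangle_r\le\Lambda^2+\frac{C\gamma R}r+\mathbf 1_{S\text{ is a bridge}}\Big[C\kappa(W_A)-c\sqrt{|S|}\,D(W_A)\Big]. \tag{23}
$$

*Sum over blocks.* Cut each trajectory of length at least $M$ into bridges of between $M$ and $2M$ legs. A shorter open path with prescribed ends forms one block. Group the remaining free strands into blocks which, with one exception, have between $M$ and $2M$ legs. There are $O(R)$ blocks, and at least $c_0R/2$ of them are bridges of at least $M$ legs.

Let $R_1$ be the power of two in $[C_2R,2C_2R)$, with $C_2$ chosen below. By a union bound, we may assume (21), (22) and the implication (23) for all these blocks and all dyadic $r\le R_1$. The rest of the argument is deterministic.

Put $E_r=\langle\Omega,\Omega\rangle_r\ge0$. We prove by induction on dyadic $r\le R_1$ that

$$
E_r\le C_3\big(R\Lambda^2+\gamma R^2/r\big). \tag{24}
$$

The case $r=1$ follows from (13). Suppose that (24) holds below $r$. Then (13) gives, with constants depending on $C_2$ and $C_3$,

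$$
\kappa_s(W_\Omega)^2+\kappa_s(W_\Omega^r)^2\lesssim\gamma\Lambda^2\frac sR+\gamma^2\quad(s<r),\qquad
\kappa_s(W^r_\Omega)^2\lesssim\Big(\frac rs\Big)^3\gamma\Lambda^2\quad(s\ge r).
$$

Hence $\|W^r_\Omega\|=o(1)$, and by (22) the bound (23) applies to every block. Summing it over the blocks, and using (22) again, we find

$$
E_r\le C\big(R\Lambda^2+\gamma R^2/r\big)+CR\,\kappa(W_\Omega)-cR\sqrt M\,D(W_\Omega).
$$

Split $\kappa$ into the ranges $s<r$, $r\le s\le R_1$ and $s>R_1$. Using (13) in the second range and $\kappa_s^2\lesssim VD^2/s$ in the third gives

$$
\kappa(W_\Omega)\le o(1)+C(R_1gE_r)^{1/2}+CC_2^{-1/2}\sqrt M\,D(W_\Omega).
$$

Choose $C_2$ so large that the last term is absorbed by half of the negative term. The middle term contributes at most $\frac12E_r+CR^2R_1g=\frac12E_r+o(R)$. Therefore

$$
E_r+R\sqrt M\,D(W_\Omega)\lesssim R\Lambda^2+\gamma R^2/r,
$$

with a constant that does not depend on $C_3$. This closes the induction.

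At $r=R_1$ we obtain $E_{R_1}\lesssim R\Lambda^2$ and $MD^2\lesssim\Lambda^4$. The scales $s\le R_1$ contribute $O(\Lambda\gamma^{1/2})$ to $\kappa(W_\Omega)$. For $s>R_1$,

$$\kappa_s\lesssim\min\big\{\Lambda(\gamma s/R)^{1/2},\ \Lambda^2(R/s)^{1/2}\big\}.$$

The sum over these scales is $O(\Lambda^{3/2}\gamma^{1/4})=O(\Lambda^{-2})$. This proves (20).

## V. Adding, merging and opening cycles

Let $n$ be admissible, and let $n^+$ be obtained by adding a free strand $S$ of $k<3K$ legs. Let $\mathcal G$ be the event that the legs $A$ of $n$ satisfy (20). Then

$$
\Xi(n^+)\,\mathbb P_{n^+}(\mathcal G)=\Xi(n)\,\mathbb P_n\big[\mathbf 1_{\mathcal G}\,\mathbb Ee^{-X-H(S)}\big],\qquad X=\langle S,A\rangle .
$$

Under both laws, $\mathcal G$ fails with negligible probability. The inner expectation equals $1-\mathbb EH+\mathbb Ef(X+H)$, and $f(X+H)\le\frac12f(2X)+\frac12f(2H)$. By (15) and (17),

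$$
\log\frac{\Xi(n^+)}{\Xi(n)}=-\mathbb EH(S)+O(\epsilon_k),\qquad\epsilon_k=\tau_k+\min\Big\{\frac{k\Lambda^4}M,\frac{k^{3/2}}{\Lambda^4V}\Big\}. \tag{25}
$$

Next, suppose that two admissible types $n,\tilde n$ differ by one of the following operations.

1. Two loops of length at least $3K$ are merged.
2. A loop of length at least $3K$ is lengthened by $j\le K$ legs.
3. A loop of length at least $3K$ is replaced by an open path of the same length with prescribed ends.

In each case we delete one or two arcs from each type so that the remainders agree.

1. Delete $K$ legs from each of the two loops, and two suitably spaced arcs of $K$ legs from the merged loop.
2. Delete $K$ legs from the shorter loop and $K+j$ from the longer one.
3. Delete $2K$ legs from the loop, and the first and last $K$ legs from the open path.

Since $VG_t-1$ is negligible for $t\ge K$, the surviving arcs are independent Brownian motions with uniform starting points, up to a negligible relative error in their law. The remainder $A$ thus has the same law, with this accuracy, under $\mathbb Q_n$ and $\mathbb Q_{\tilde n}$.

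Given $A$, the deleted arcs $S$ are independent bridges. On $\mathcal G$ they have $\sigma^2\lesssim\Lambda^{-2}$ and $\kappa\lesssim\Lambda^{-2}$. Their mutual interaction is at least $-C\gamma$ and has second moment $O(\tau_{2M})$. Hence (14), (17) and the convexity of $f$ give $\mathbb Ee^{-\langle S,A\rangle-H(S)}=1+O(\Lambda^{-2})$. Restricting both partition functions to $\mathcal G$ as before, we conclude that

$$
\Xi(\tilde n)=\big(1+O(\Lambda^{-2})\big)\,\Xi(n). \tag{26}
$$

Put $\epsilon_k=\Lambda^{-2}$ for $k\ge3K$. Let $\ell(n)=\sum_{k\ge3K}kn_k$, and let $F(\ell)$ be $\log\Xi$ for a single loop of length $\ell$. Starting from an admissible type without open path, we remove the short loops one at a time and merge the others into the longest. All intermediate types are admissible. By (25) and (26),

$$
\begin{gathered}
\log\Xi(n)=-g\sum_{k<3K}\alpha_kn_k+F(\ell(n))+O\Big(\sum_k\epsilon_kn_k\Big),\\
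|F(\ell)-F(\ell')|\lesssim\Lambda^{-2}\big(1+|\ell-\ell'|/K\big)\qquad(c_0V\le\ell,\ell'\le2N).
\end{gathered}\tag{27}
$$

## VI. The law of the permutation

We now assume the hypothesis of (2) and put $\theta=\Lambda^5$. For large $L$, the preceding sections apply both to $g$ and to $\theta g$.

We first need an upper bound for types that are not admissible. Let $n$ be any type with $N$ legs, and let $n^*$ contain one further loop, of length $N$. The tilted law of this loop alone is translation invariant. Jensen's inequality for the cross term therefore gives $\Xi(n^*)\ge\Xi(n)e^{F(N)}$.

The type $n^*$ is admissible. We apply (27) to it at coupling $\theta g$, and note that $\Lambda^{-2}N/K\lesssim\Lambda^4R$. Since $H$ is linear in the coupling, $\Xi_g\le\Xi_{\theta g}^{1/\theta}$. For every $n$ without open path, it follows that

$$
\log\Xi(n)\le-g\sum_{k<3K}\alpha_kn_k+C\sum_k\epsilon_kn_k+\frac{CR}{\Lambda}. \tag{28}
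$$

Let $\bar\ell=\lfloor N-\sum_{k<3K}kq_k\rfloor$, and define

$$
\begin{aligned}
Y&=\log\Xi(n)+g\sum_{k<3K}\alpha_kq_k-F(\bar\ell),\\
Y_1&=\Big|g\sum_{k<3K}\alpha_k(n_k-q_k)\Big|+\sum_k\epsilon_kn_k+\Lambda^{-2}\Big(1+\Big|\sum_{k<3K}\frac kK(n_k-q_k)\Big|\Big).
\end{aligned}
$$

For admissible $n$, (27) gives $|Y|\lesssim Y_1$. For all $n$, (28) and $F(\bar\ell)\ge-g\alpha_{\bar\ell}$ give $Y\le CY_1+CR/\Lambda$.

By (17), $(g\alpha_k)^2\lesssim\tau_k$ for $k<3K$. Together with (9), this shows that each of

$$
\sum_{k<3K}q_k(g\alpha_k)^2,\qquad\sum_{k<3K}\frac{g|\alpha_k|}k,\qquad\sum_k\frac{q_kk^2}{K^2},\qquad\sum_{k\le N}\Big(q_k+\frac1k\Big)\epsilon_k
$$

tends to zero. In the last sum, we use the second entry of the minimum in (25) against $q_k$, and the first against $1/k$. The result is $O(\Lambda^{-1})$.

The Poisson description of $\mathbb Q$ and (10) now show that $Y_1\to0$ in probability, and that $\mathbb Q[e^{\lambda Y_1}]$ stays bounded for every fixed $\lambda$. They also give

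$$\mathbb Q\Big[\exp\frac1M\Big(\sum_{k<M}kn_k-\sum_kkq_k\Big)\Big]\lesssim1.$$

By Markov's inequality, the inadmissible types have total probability $O(e^{-cR})$. The Cauchy–Schwarz inequality then yields

$$
\mathbb Q\big[e^{CY_1+CR/\Lambda};\ n\text{ not admissible}\big]\to0. \tag{29}
$$

Thus $\mathbb Q|e^Y-1|\to0$. Since $e^Y$ is a constant multiple of $\Xi(n)$, (7) proves (2).

The description of $\mathbb Q$ in Section II therefore holds for the interacting gas, up to an error that vanishes in total variation. In particular,

$$\sum_k|\pi_k-\pi_k^0|\le2d_N\to0.$$

By (9), the cycles of length at least $k_L$ carry the fraction $1-\eta_c/\eta$ whenever $1\ll k_L\ll N$. This gives the second statement in (4). The macroscopic cycles follow the Poisson–Dirichlet law of parameter one, and the longest has mean length $(0.624\ldots+o(1))(1-\eta_c/\eta)N$ [15].

## VII. Off-diagonal long-range order

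Let $n^{k,y}$ be the type $n$ with one loop of length $k$ replaced by a Brownian bridge from $0$ to $y$. The Feynman–Kac formula gives

$$
\frac{V\rho_N(0,y)}{Z_N}=\frac1{\mathbb Q[\Xi]}\sum_n\mathbb Q(n)\sum_k\frac{kn_k}N\,\frac{G_k(y)}{G_k(0)}\,\Xi(n^{k,y}). \tag{30}
$$

All terms are nonnegative. We integrate those with $k<3K$ over $y$. By translation invariance, the average of $\Xi(n^{k,y})G_k(y)/G_k(0)$ is $1/z_k$ times the partition function with a free open path.

If $n$ is not admissible, we add a loop of length $N$ as in Section VI. We then use (25) or (26), at coupling $\theta g$, to replace the open path by a loop. This shows that (28) also bounds the partition function with the open path. Since $\sum_kkn_k=N$, (29) implies that these types contribute $o(1)$ to the spatial average of (30).

Now let $n$ be admissible. For $k\ge3K$, (26) gives $\Xi(n^{k,y})=(1+O(\Lambda^{-2}))\Xi(n)$, and $G_k(y)/G_k(0)-1$ is negligible. These terms sum to $\sum_{k\ge3K}\pi_k+o(1)$, uniformly in $y$.

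For $k<3K$, (25) shows that the open path and the loop have comparable partition functions. The spatial average of these terms is at most

$$
C\sum_{k<3K}\frac{\pi_k}{z_k}\le C\sum_{k<3K}\frac{\pi_k^0}{z_k}+Cd_N\lesssim\frac KN+d_N\to0 .
$$

Here we used the ideal-gas relation $\pi^0_k/z_k=Z^0_{N-k}/(NZ^0_N)\le1/N$ [1]. The cutoffs $3K$ and $L^2$ give the same limit by Section VI, so (4) follows. In particular, the condensate fraction, which is the spatial average of (30), tends to $1-\eta_c/\eta$.

## VIII. Larger couplings

To prove (3), we drop the assumption $g\le\gamma/R^2$ and take $g\le1$. Add a loop of length $k=1$ or $2$ to any type $n$ with at most $N$ legs, obtaining $n^+$.

The new loop has $H=O(g)$. Its interaction $X$ with the other legs $A$ satisfies

$$\mathbb EX=0,\qquad X\ge-Cg,\qquad\mathbb EX^2\lesssim b(W_A)^2/V\lesssim g\mathcal V(A)/V.$$

Tilting by $e^{-H}$ lowers the mean of $H$, so $\mathbb P_n[\mathcal V]\le\mathbb Q_n[\mathcal V]\lesssim gV$. Therefore, uniformly in $n$,

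$$\Xi(n^+)/\Xi(n)=1-g\alpha_k+O(g^2).$$

Consider the move that replaces two fixed points by one cycle of length 2. It multiplies $\mathcal L=\Xi/\mathbb Q[\Xi]$ by $\exp[-g(\alpha_2-2\alpha_1)+O(g^2)]$. By (8),

$$\alpha_2-2\alpha_1=\frac{\int vG_1^2}{G_2(0)}-\frac{v_0}V,$$

which has a positive limit. For $g\le g_0$, each move thus lowers $\log\mathcal L$ by at least $cg$.

This move arranges the types with $N$ legs into chains. For $t>1$, each chain has at most $1+Cg^{-1}\log t$ elements with $1/t\le\mathcal L\le t$.

The move multiplies $\mathbb Q(n)$ by $n_1(n_1-1)z_2/[2(n_2+1)z_1^2]$. For $a\ge1$, with probability at least $1-C/a^2$, we have $|n_k-z_k/k|\le a\sqrt V$ for $k=1,2$. Starting from such a type, the multiplier is $1+O(a/\sqrt V)$ during the next $\lfloor\sqrt V\rfloor$ moves. That type therefore carries at most a fraction $C_a/\sqrt V$ of the weight of its chain. Consequently,

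$$
\mathbb Q(1/t\le\mathcal L\le t)\le\frac C{a^2}+\frac{C_a(1+g^{-1}\log t)}{\sqrt V}.
$$

If $g\sqrt V\to\infty$, the left side tends to zero, since $a$ is arbitrary. Also $\mathbb Q(\mathcal L>t)\le1/t$. Hence $d_N=\mathbb Q[(1-\mathcal L)_+]\ge(1-1/t)^2-o(1)$ for every $t$, which proves (3).

## IX. Conclusion

Below the condensation temperature, a repulsive short-range interaction leaves the law of the whole permutation asymptotically unchanged up to a coupling of order $N^{-1/2}$, apart from logarithms. In this range the long cycles also measure the off-diagonal long-range order. At larger couplings the permutation distinguishes the interacting gas from the ideal one, so the exponent $1/2$ cannot be improved. We have not optimized the power of the logarithm, and we have not settled the window between (2) and (3). Hard-core potentials, and the identity (4) at fixed coupling, are outside the scope of this argument.

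## Appendix A: Derivation of (14)–(16)

First let $\omega$ be a Brownian motion from any point, during any time interval of length $u\in[\frac12,2M]$, and put $\sigma^2=uD^2+\kappa^2$. Let $\phi_s(y)$ be the expected integral of $W$ from time $s$ to the end, given $\omega(s)=y$.

The function $W_p-w_p$ has a primitive bounded by $2b_p$. Integration by parts therefore gives, with $u_s$ the remaining time,

$$
\phi_{s,p}=w_p\int_0^{u_s}e^{-p^2t/2}dt+O(b_p),\qquad|\phi_{s,p}|\le a_p:=|w_p|\min(u,2/p^2)+Cb_p .
$$

A shell $s$ contains $O(V/s^3)$ momenta. By the Cauchy–Schwarz inequality, $\sum a_p\lesssim\kappa$, so $|\phi|\lesssim\kappa$. Also $V\sum|p|^3a_p^2\lesssim\kappa^2$.

By Itô's formula, $X$ is the initial value of $\phi$ plus the martingale $\mathcal M=\int\nabla\phi\cdot d\omega$. The conditional expectation of the remaining quadratic variation of $\mathcal M$ is a double Fourier sum. Its diagonal part is $\int\sum p^2|\phi_{t,p}|^2dt\lesssim\sigma^2$. Its off-diagonal part is bounded by

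$$
2\sum_{p\ne q}\frac{|p|a_p\,|q|a_q}{|p-q|^2}\le2\sum_pp^4a_p^2\sum_{q\ne0,p}\frac1{q^2|p-q|^2}\lesssim V\sum_p|p|^3a_p^2\lesssim\kappa^2 .
$$

Khasminskii's argument [16] now gives $\mathbb E[\mathcal M]^m\le m!\,(C\sigma^2)^{m-1}\mathbb E[\mathcal M]$, where $[\mathcal M]$ is the total quadratic variation. With the Burkholder–Davis–Gundy inequality, we obtain

$$
|\mathbb EX|\lesssim\kappa,\qquad\mathbb EX^2\lesssim\sigma^2,\qquad\mathbb E|X|^m\le(Cm)^m\sigma^{m-2}\,\mathbb EX^2\quad(m\ge2). \tag{A1}
$$

Hence $\mathbb Ef(\lambda X)\lesssim\lambda^2\mathbb EX^2$ for $|\lambda|\sigma\le c$.

If $u\ge2L^2$, the diagonal part over the first half of the interval gives $\mathbb EX^2\ge cuD^2-C\kappa^2$. If the starting point is uniform, the off-diagonal terms vanish, and

$$
\mathbb EX^2\lesssim\sum_p|w_p|^2\min(u^2,u/p^2)+ub^2/V\lesssim\min\big\{u(D^2+b^2/V),\ u^{3/2}\kappa^2/V\big\}.
$$

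Each half of a strand has bounded density with respect to a Brownian motion, run forward or backward from its end. For a free strand, that motion has a uniform starting point. The convexity of $f$ gives the bounds on $\mathbb Ef(\lambda X)$ in (14) and (15), and (A1) gives $\mathbb EX^4\lesssim\sigma^4$. For a free strand, $\mathbb EX=0$ by translation invariance. For a bridge, the two densities differ negligibly from one, and $\sigma\le L^C\kappa$. Hence $|\mathbb EX|\lesssim\kappa$.

For (16), split off the last $K_0=\lceil L^2\Lambda^2\rceil=o(k)$ legs of the bridge. The rest has density $1+o(1)$ with respect to Brownian motion. The last part contributes $O(\sqrt{K_0}D+\kappa)$ in $L^2$. Thus $\|X\|_2\ge c\sqrt kD-C\kappa$.

If $\sqrt kD$ exceeds a large multiple of $\kappa$, then $\mathbb E|X|\ge\|X\|_2^3/\|X\|_4^2\ge c\sigma$. Since $|\mathbb EX|\lesssim\kappa$, the negative part of $X$ then has mean at least $c\sigma$, and the Paley–Zygmund inequality gives (16). Otherwise $\sigma\lesssim\kappa$, and (16) follows from Chebyshev's inequality.

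## Appendix B: Derivation of (17) and (18)

Number the $k$ legs of a block consecutively along its strands. Fix $t$, put $x_j=\omega_j(t)$, and let $\mathcal F_j$ be generated by the first $j$ legs.

Given $\mathcal F_j$, a point on a later strand is uniform. A later point $x_{j'}$ on the same strand is a mixture of Gaussians. Their variance is at least half the smaller of two numbers: the number of legs strictly between $j$ and $j'$, and the number of legs after $j'$ on that strand. For an $\mathcal F_j$-measurable function $\psi\ge0$, it follows that

$$
\mathbb E\Big[\sum_{j'\ge j}\psi(x_{j'})\,\Big|\,\mathcal F_j\Big]\lesssim\sum_{m=0}^k\|G_{m/2}*\psi\|_\infty,\qquad G_0*\psi=\psi. \tag{B1}
$$

We use the discrete form of Khasminskii's lemma. If $y_j\ge0$ is adapted and $\mathbb E[\sum_{j'\ge j}y_{j'}|\mathcal F_j]\le a$ for all $j$, then $\mathbb E(\sum y_j)^m\le m!\,a^m$.

*Occupation numbers.* Take $\psi=G_{2s^2}(x-\cdot)$, so that $a\lesssim1/s+k/V$. A union bound over a unit grid of points $x$ gives, for $s\ge1$,

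$$
\Pr\big(\mu_S(s,t)>\lambda(1/s+k/V)\big)\lesssim Ve^{-c\lambda}. \tag{B2}
$$

Now take a grid of times with spacing of order $1/V$. Except with probability $O(e^{-cV})$, no leg moves by more than one between neighboring grid times. Since $k/V\lesssim1/s$ for $s\le R$, a further union bound proves the first part of (18).

*Smoothed self-interaction.* By Jensen's inequality, it suffices to prove the second part of (18) at fixed $t$. Let $\chi_j$ indicate that the first $j$ legs satisfy, at time $t$, the bounds that define $O_S$. Put

$$y_j=gv_0\,\chi_j\sum_{i\le j}G_{r^2}(x_j-x_i).$$

On $O_S$, the integrand of $\langle S,S\rangle_r$ is at most $2\sum y_j$.

Consider an interval $J$ of indices and the conditional expectation of $\sum_{j'\in J,\,j'\ge j}y_{j'}$ given $\mathcal F_j$. By (B1), the terms with $i\le j$ contribute at most

$$
Cg\Big[\sum_{1\le m\le R^2}\frac{\gamma R}{\sqrt m}+\sum_{R^2<m\le2M}M\big(m^{-3/2}+V^{-1}\big)\Big]\lesssim gR^2\le\gamma .
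$$

Conditioning on $\mathcal F_i$, we see that the terms with $i>j$ contribute at most $Cg|J|(1/r+1/R)$.

Divide the block into $O(1+\gamma R/r)$ intervals on which this last quantity is less than a small constant. On each interval, the conditional expectation of $\exp(6\sum_Jy_j)$ is at most 2. Multiplying these bounds proves (18).

*Unsmoothed self-interaction.* Let $A'$ and $A''$ be an earlier and a later part of a strand of $k$ legs, or two independent strands of at most $k$ legs. Let $I\ge0$ be their interaction (5) without the subtraction of $v_0/V$. At fixed $t$, condition on $A'$ and apply (B1) with $\psi=g\sum_{i\in A'}v(\cdot-x_i)$. This gives

$$a\lesssim g\sum_{m\le k}\mu_{A'}\big(\sqrt{1+m/2},\,t\big).$$

By (B2) and Minkowski's inequality,

$$
\mathbb EI^2\lesssim g^2\Lambda^2\big(k+k^4/V^2\big). \tag{B3}
$$

The same bound holds for $\langle A',A''\rangle$, which proves the assertion about two bridges.

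For a Brownian motion of $k$ legs we use Varadhan's dyadic decomposition [17]. Halving repeatedly writes $H-\mathbb EH$ as a sum, over $O(\Lambda)$ levels, of centered cross terms $I-\mathbb EI$. The terms of one level are independent, because they depend on disjoint increments. By (B3), their second moments sum to $O(g^2\Lambda^2(k+k^4/V^2))$.

Since $I\ge0$, we have $\mathbb Ee^{-\lambda(I-\mathbb EI)}\le e^{\lambda^2\mathbb EI^2/2}$ for every $\lambda>0$. Hölder's and Minkowski's inequalities across the levels give

$$\mathbb Ee^{-\lambda(H-\mathbb EH)}\le e^{C\lambda^2\tau_k},\qquad\operatorname{Var}H\lesssim\tau_k.$$

Finally, by (6),

$$\mathbb EH=g\sum_{j<k}(k-j)m_j-gk\sum_{j\ge1}m_j=O(g\sqrt k).$$

This proves (17) for Brownian motion.

For a general strand with $k\ge2$, split the legs into two halves and write $H=H(A')+H(A'')+\langle A',A''\rangle$. Each half has bounded density with respect to Brownian motion. The cross term is at least $-C\gamma$, so $f(\lambda\langle A',A''\rangle)\lesssim\langle A',A''\rangle^2$ for fixed $\lambda>0$. Convexity and (B3) give (17). For $k=1$, $H$ is a constant of order $g$.
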